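\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\QCSP}{\mathrm{QCSP}}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\Taut}{\mathrm{Taut}}
\newcommand{\SAT}{\mathrm{SAT}}
\newcommand{\qp}{\mathrm{qp}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\Span}{\mathsf{Span}}
\newcommand{\Ptr}{\mathsf{Ptr}}
\newcommand{\Tab}{\mathsf{Tab}}
\newcommand{\Gate}{\mathsf{Gate}}
\newcommand{\Lp}{\mathsf{Loop}}
\newcommand{\Cert}{\mathsf{Cert}}
\newcommand{\op}{\mathsf{op}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbf{E}}
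\newcommand{\code}[1]{\langle #1\rangle}

\title{From circuits to quantified constraints and back:\\ the complexity degrees of the QCSP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which complexities the quantified constraint satisfaction problem (QCSP) can have over finite structures, up to quasipolynomial-time Turing equivalence. Apart from Pspace, they are exactly the complexities of the $\forall\exists$ constraint problems whose constraints are computed from the universal variables by an arbitrary polynomial-time function. At or below SAT, they are exactly the complexities of the tautology problems of polynomial-time recognisable classes of circuits, closed under identification of variables.

The main step compiles any such problem into a single finite structure. We control every sentence over this structure, however malformed: it has a counterexample of polylogarithmic weight, or is false for a syntactic reason, or splits into instances of the given problem and parts with few universal variables.

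It follows that the degrees of QCSPs below SAT are dense. We also show that every QCSP, with or without constants, is NP-hard or in co-NP.
\end{abstract}

\section{Introduction}

The \emph{constraint satisfaction problem} $\CSP(\mathcal A)$ is the evaluation problem, on a fixed finite structure $\mathcal A$, for sentences built with $\exists$ and $\wedge$. Bulatov \cite{Bulatov} and Zhuk \cite{ZhukCSP} proved that it is always in P or NP-complete. Allowing $\forall$ as well gives $\QCSP(\mathcal A)$. The central problem about the QCSP is to say what replaces this dichotomy.

For many years the only complexities in sight were P, NP-complete and Pspace-complete. Chen \cite{Chen08} explained membership in NP by \emph{collapsibility}: it suffices to test the assignments in which all but a few universal variables take one fixed value. Carvalho, Madelaine and Martin \cite{CMM} tied this notion to the \emph{polynomially generated powers} property (PGP). They closed their paper by asking where the boundaries between the complexities lie, and by repeating Chen's conjecture \cite{Meditations} that, in the presence of constants, the PGP characterises membership in NP.

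The algebraic half of this programme succeeded. Powers of a finite algebra are either polynomially or exponentially generated \cite{ZhukGap}, and the PGP does place the QCSP in NP \cite{CMMZ,ZhukPGP}. The conjecture did not survive. Zhuk and Martin \cite{ZM} found tractable QCSPs without the PGP, as well as QCSPs complete for co-NP, DP and $\Theta_2^P$. Zhuk \cite{ZhukPi} then proved that every QCSP is Pspace-complete or in $\Pi_2^P$, and that $\Pi_2^P$-completeness occurs. This brought the number of known complexities to seven. He asked whether there are others, suggested that there may be none, and listed six possible gaps between them \cite[Questions 4 and 5]{ZhukPi}.

We give a description of all the complexities that occur. There is one evident limit on what a QCSP can express: whoever can ask whether a sentence is true can also ask this after identifying some of its universal variables. We show that below SAT this is the only limit.

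\section*{Principal contributions}

\subsection*{The degrees of the QCSP.}

Write $\le_\qp$ for Turing reducibility in time $2^{(\log n)^{O(1)}}$ and $\equiv_\qp$ for the associated equivalence. Hardness and completeness always refer to polynomial-time many-one reductions. If $u$ is a word of variables, possibly with repetitions, and $\alpha$ assigns letters to the variables, then $\alpha(u)$ is the resulting word of letters.

\begin{definition}
Let $\Sigma$ and $D$ be finite non-empty sets and let $k\ge 0$.
\begin{enumerate}[(i)]
\item Let $L\subseteq\{0,1\}^*\times\Sigma^*$ be in P. An instance of $\Taut(L)$ is a string $x$ and a word $u$ of variables. It is true if $(x,\alpha(u))\in L$ for every assignment $\alpha$ into $\Sigma$.
\item Let $F$ be a polynomial-time function from $\{0,1\}^*\times\Sigma^*$ to the subsets of $D^k$. An instance of $\Pi(F)$ is a list of constraints $(x,u;y_1,\dots,y_k)$, where $x$ is a string, $u$ is a word of universal variables and the $y_i$ are existential variables. It is true if for every assignment $\alpha$ of the universal variables into $\Sigma$ there is an assignment $\beta$ of the existential variables into $D$ such that $(\beta(y_1),\dots,\beta(y_k))\in F(x,\alpha(u))$ for all constraints.
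\end{enumerate}
\end{definition}

One may think of $x$ as a circuit from some polynomial-time recognisable class. Then $\Taut(L)$ asks whether the circuit becomes a tautology when its inputs are identified according to $u$. For $k=0$, an instance of $\Pi(F)$ is a conjunction of instances of a problem $\Taut(L)$. Nothing is assumed of $L$ and $F$ beyond polynomial time.

\begin{theorem}\label{thm:main}
Up to $\equiv_\qp$, the problems $\QCSP(\mathcal A)$, for finite $\mathcal A$, are exactly the Pspace-complete problems and the problems $\Pi(F)$.
\end{theorem}

\begin{theorem}\label{thm:low}
Up to $\equiv_\qp$, the problems $\QCSP(\mathcal A)$ with $\QCSP(\mathcal A)\le_\qp\SAT$ are exactly the problems $\Taut(L)$. They include every QCSP that is not NP-hard.
\end{theorem}

For the CSP, fixing a finite template leaves two complexities. For the QCSP it leaves every complexity that an arbitrary polynomial-time test can produce. Feder and Vardi \cite{FV} proved universality theorems for logics slightly larger than the finite-domain CSP, and Bodirsky and Grohe \cite{BG} did so for infinite templates. We know of no published result of this kind for finite-domain QCSPs. Our equivalences are quasipolynomial, and we do not determine the finer polynomial-time degrees.

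\subsection*{Collapsibility and certified circuits.}

It is easy to simulate a circuit by a sentence. The difficulty is to ensure that all other sentences over the same structure are no harder. They may join pieces of different circuits in any way, and may identify the very variables that were meant to check their shape. Simulating machines inside powers of a finite algebra goes back to McKenzie \cite{McKenzie}. Here we need a simulation whose every misuse can be detected quickly.

We obtain it in two steps. In \S\ref{sec:cert} we build a finite partial algebra in which each gate of a circuit must be certified before it is used. In \S\ref{sec:tame} we attach to each gate a one-bit fingerprint which, as a function of the variables, determines the value of the gate. Together they give a polylogarithmic form of collapsibility: a faulty computation already fails at an assignment that gives one fixed value to all but polylogarithmically many variables. In \S\ref{sec:structure} the algebra becomes a template.

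\subsection*{Back to complexity.}

In \S\ref{sec:back} we prove the converse direction, which rests on the main theorem of \cite{ZhukPi}. The same argument confirms the fourth of Zhuk's proposed gaps.

\begin{theorem}\label{thm:gap}
For every finite $\mathcal A$, the problem $\QCSP(\mathcal A)$ is NP-hard or in co-NP.
\end{theorem}

The list of seven, on the other hand, is far from complete. The degrees of QCSPs below SAT are dense (Corollary~\ref{cor:dense}), so there are infinitely many unless NP is in quasipolynomial time. They also include the degree of finding a basis of any affine space with a polynomial-time membership test (Corollary~\ref{cor:affine}).

\section{Preliminaries}

Structures are finite and have finite relational signatures. Constants may be present, as unary relations. A \emph{pH-sentence} is a prenex sentence built from atoms and equalities with $\exists$, $\forall$ and $\wedge$, and $\QCSP(\mathcal A)$ is the problem of evaluating pH-sentences on $\mathcal A$. Logarithms are binary, $[m]=\{0,\dots,m-1\}$, and $\var(u)$ is the set of variables in $u$.

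Besides the CSP dichotomy we use the following two results.

\begin{theorem}[Zhuk {\cite[Theorem 3]{ZhukPi}}]\label{thm:zhuk}
If $\QCSP(\mathcal A)$ is not Pspace-hard, there is a polynomial $N$ with the following property. Whenever $\exists y_0\forall x_1\exists y_1\dots\forall x_n\exists y_n\,\Psi$ is a false pH-sentence, there is $S\subseteq A^n$ with $|S|\le N(n)$ such that
$\exists y_0\forall x_1\exists y_1\dots\forall x_n\exists y_n\,((x_1,\dots,x_n)\in S\to\Psi)$ is false.
\end{theorem}

\begin{theorem}[Fagin \cite{Fagin}; see \cite{Graedel} for this form]\label{thm:fagin}
Consider structures on $[m]$, $m\ge2$, with built-in predicates for successor, first element and last element. Every class of such structures that is in P is defined by a sentence $\exists\bar R\,\forall x_1\dots x_d\,\theta$, with $\bar R$ a tuple of relations and $\theta$ quantifier-free. The relations $\bar R$ record a deterministic computation and can be found in polynomial time.
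\end{theorem}

An \emph{algebra} will be a finite many-sorted algebra with finitely many partial operations. Its sorts are disjoint. One of them is the \emph{input sort}, which contains a letter $0$ and is not the result sort of any operation. A \emph{circuit} is a sequence of gates, each of which is an input gate or applies an operation to earlier gates of the right sorts. A \emph{labelling} is a word of variables, one for each input gate. Under a labelling each gate computes a partial function of the assignment, and the circuit is \emph{total} if all these functions are total. The \emph{weight} of an assignment is the number of variables not sent to $0$.

\begin{definition}\label{def:tame}
Let $\mathbb E$ be an algebra and $\mathscr C$ a polynomial-time recognisable class of circuits over $\mathbb E$. Assume that each member is total under every labelling, begins with an input gate, and has $2^r$ gates for some $r\ge1$.

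An \emph{$(X,s)$-function} is the function computed by a gate of a member of $\mathscr C$ with at most $s$ gates, under a labelling $u$ with $\var(u)=X$. An \emph{$(X,s)$-term} is a variable of $X$, or one operation of $\mathbb E$ applied to $(X,s)$-functions. These may come from different circuits and labellings.

The class $\mathscr C$ is \emph{tame} if there is $K_0(s)=(\log s)^{O(1)}$ such that, whenever $|X|>K_0(s)$:
\begin{enumerate}[(i)]
\item an $(X,s)$-term that is not total is undefined at an assignment of weight at most $K_0(s)$;
\item two total $(X,s)$-terms that differ do so at an assignment of weight at most $K_0(s)$.
\end{enumerate}
\end{definition}

\section{Certified circuits}\label{sec:cert}

Tameness concerns only one misplaced operation. We now build an algebra in which no more than one can occur before it is detected. We call the circuits over this new algebra \emph{derivations}, and their gates \emph{nodes}. Derivations are always labelled.

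Let $\Delta_0$ be the input sort of $\mathbb E$. The new input sort is $\Delta=\Delta_0\times\{0,1\}^{1+d}$, for a number $d$ chosen below. A variable $v$ thus has a \emph{data letter} $v^0$, a \emph{probe bit} $v^\circ$ and \emph{address bits} $v^1,\dots,v^d$. We identify a set $X$ of variables with the function $\bigvee_{v\in X}v^\circ$, which determines it, and call this a \emph{set bit}.

\begin{theorem}\label{thm:cert}
Let $\mathscr C$ be tame. There are an algebra $\mathbb M$ and a bound $K(s)=(\log s)^{O(1)}$ as follows. Each sort of $\mathbb M$ has a binary operation $\mathsf{eq}$ that is defined exactly on equal arguments. For each sort $\tau$ of $\mathbb E$ there is a sort $\Cert_\tau$, a copy of $\{0,1\}\times\tau$. Moreover:
\begin{enumerate}[(a)]
\item Given $C\in\mathscr C$, a labelling $u$ with $\var(u)=X$, and a gate computing $g$, one can construct in quasipolynomial time a total derivation in the variables $X$ with a $\Cert$ node computing $(X,g)$.
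\item A derivation with at most $s$ nodes that is not total is undefined at an assignment of weight at most $K(s)$.
\item In a total derivation with at most $s$ nodes, each $\Cert$ node computes $(X,g)$, where $X$ is a set bit and $g$ depends only on the data letters of $X$. If $|X|>K(s)$, then $g$ is an $(X,s)$-function, and a circuit, labelling and gate witnessing this can be found in polynomial time.
\end{enumerate}
\end{theorem}

The idea is to store a description of the circuit in a table, addressed by a word $Z$ of variables. This is reliable when $Z$ has no repetitions. We cannot demand that, since identifying variables preserves totality. Instead we demand that each gate be confirmed for \emph{all} choices of $Z$.

\subsection{Words and tables}

Regard a circuit with $m$ gates as a structure on $[m]$. It has a unary relation for the input gates and one for each operation, and binary relations saying that one gate is the $i$th argument of another. Apply Theorem~\ref{thm:fagin} to $\mathscr C$, and add to $\theta$ a conjunct that excludes $m=1$. Merge all the relations, including $\bar R$, into one map $[m]^e\to\Omega$ with $e\ge 2$ and $\Omega$ finite. A relation of smaller arity is read by repeating its last argument. We may assume that $d>e$.

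A \emph{table} is a map $T$ that sends each element of $[m]^e$ to a pair consisting of a symbol in $\Omega$ and a variable. The variable in $T(a,\dots,a)$ will label the input gate $a$. We write $\var(T)$ for the set of all variables in $T$.

For a word $Z=z_1\dots z_r$ of variables, let $x_i\in[2^r]$ be the number with binary digits $z_1^i\dots z_r^i$. The following properties of the word $\alpha(Z)\in\Delta^*$ are regular:
\begin{itemize}
\item at least one letter has probe bit $1$, and likewise at least two letters;
\item $x_i<x_j$, \ $x_j=x_i+1$, \ $x_i=0$, \ $x_i=2^r-1$.
\end{itemize}
Fix a homomorphism from $\Delta^*$ to a finite monoid that recognises them all. The \emph{code} $\code Z$ is the image of $\alpha(Z)$, viewed as a function of $\alpha$.

\begin{lemma}\label{lem:code}
The code $\code Z$ determines $\var(Z)$. If $Z$ has no repetitions and $\code{Z'}=\code Z$, then $Z'=Z$.
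\end{lemma}
\begin{proof}
Setting a single probe bit to $1$ shows whether a variable occurs never, once or more often. For distinct $v,w$ that occur once, put $v^1=w^2=1$ and all other bits to $0$. Then $x_1>x_2$ if and only if $v$ precedes $w$.
\end{proof}

If $m=2^{|Z|}$, the \emph{view} of $T$ is the array of all the entries $T(x_{i_1},\dots,x_{i_e})$, for $1\le i_1,\dots,i_e\le d$, with each variable replaced by its probe bit. At any one assignment it is an object of bounded size. If $Z$ has no repetitions, the view as a function determines $T$, because the $x_i$ range freely and independently of the probe bits.

\subsection{The operations}

The sorts of $\mathbb M$, besides $\Delta$ and a one-element sort for the results of $\mathsf{eq}$, consist of tuples with the following components.
\begin{center}
\begin{tabular}{ll}
$\Span(Y,W)$ & two set bits\\
$\Ptr(Z,a)$ & a code, and bits $p_1,p_2$ that say whether $x_1=a$ and whether $x_2=a$\\
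$\Tab(Z,T)$ & a code, a view, and the set bit $\var(T)$\\
$\Gate(Z,T,a,g)$ & the components of $\Tab(Z,T)$ and $\Ptr(Z,a)$, and a value $g$\\
$\Lp(Z,X,Y,g)$ & a code, two set bits, and a value $g$\\
$\Cert(X,g)$ & a set bit and a value $g$
\end{tabular}
\end{center}
The last three come in one version for each sort of $\mathbb E$, in which $g$ lies. We call $g$ the \emph{data component} and the others \emph{control components}. The names $T$ and $a$ describe the intended meaning, which an arbitrary derivation need not respect.

We write the operations as rules. Each acts at one assignment at a time. It is defined when its side conditions hold and the components of its premises match as the notation indicates. A premise $v$ is a node of the input sort, and $\varepsilon$ is the empty word.

\paragraph{Size.}
\begin{itemize}
\item[(S1)] $\vdash\Span(\emptyset,\emptyset)$.
\item[(S2)] $\Span(\emptyset,W),\ v\vdash\Span(\emptyset,W\cup\{v\})$.
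\item[(S3)] $\Span(Y,W),\ \Span(Y,W\cup\{v\}),\ v\vdash\Span(Y\cup\{v\},W)$.
\end{itemize}

\paragraph{Pointers and tables.}
\begin{itemize}
\item[(P1)] $\vdash\Ptr(\varepsilon,0)$, with $p_1=p_2=1$.
\item[(P2)] For each bit $b$: $\Ptr(Z,a),\ v,\ \Span(\var(Zv),\emptyset)\vdash\Ptr(Zv,2a+b)$. The new $p_i$ is $1$ when the old one is $1$ and $v^i=b$.
\item[(T1)] For each $\omega\in\Omega$: $v\vdash\Tab(\varepsilon,T)$, where the only entry of $T$ is $(\omega,v)$.
\item[(T2)] $(\Tab(Z,T_b))_{b\in\{0,1\}^e},\ v,\ \Span(\var(Zv),\emptyset)\vdash\Tab(Zv,T)$, where $T(2a+b)=T_b(a)$. Position $(i_1,\dots,i_e)$ of the new view is copied from the same position of the premise with $b=(v^{i_1},\dots,v^{i_e})$. The new set bit is the disjunction of the old ones.
\end{itemize}

\paragraph{Gates.}
Let $\Theta$ be the following condition on a code and a view. First, $\theta(x_1,\dots,x_d)$ holds. Second, if $x_d=0$ and $(x_1,\dots,x_e)$ is not of the form $(a,\dots,a)$ with $a$ an input gate, then the entries at $(x_1,\dots,x_e)$ and $(x_d,\dots,x_d)$ have the same probe bit. Below, $X$ stands for $\var(T)$.
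\begin{itemize}
\item[(G1)] $\Tab(Z,T),\ \Ptr(Z,a),\ v\vdash\Gate(Z,T,a,v^0)$. The side conditions are:
\begin{itemize}
\item $\Theta$ holds and $v^\circ\le X$;
\item if $p_1=1$, then $x_1$ is an input gate and the entry at $(x_1,\dots,x_1)$ has probe bit $v^\circ$.
\end{itemize}
\item[(G2)] For each $h$-ary operation $\op$ of $\mathbb E$:
\[\Tab(Z,T),\ \Ptr(Z,a),\ \bigl(\Gate(Z,T,a_i,g_i),\ \Cert(X,g_i)\bigr)_{i\le h}\ \vdash\ \Gate(Z,T,a,\op(g_1,\dots,g_h)).\]
The side conditions are:
\begin{itemize}
\item $\Theta$ holds and $\op(g_1,\dots,g_h)$ is defined;
\item if $p_1=1$ in the pointer to $a$, then gate $x_1$ applies $\op$;
\item if moreover $p_2=1$ in the $i$th $\Gate$ premise, then $x_2$ is the $i$th argument of $x_1$.
\end{itemize}
\end{itemize}

\paragraph{Loops.}
\begin{itemize}
\item[(L1)] $\Gate(Z,T,a,g)\vdash\Lp(Z,X,X,g)$, where $X=\var(T)$.
\item[(L2)] $\Lp(Zv,X,X,g),\ \Ptr(Z,a),\ v\vdash\Lp(Z,X,\{v\},g)$.
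\item[(L3)] $\Lp(Z,X,Y,g),\ \Lp(Z,X,Y',g)\vdash\Lp(Z,X,Y\cup Y',g)$.
\item[(L4)] $\Lp(\varepsilon,X,X,g)\vdash\Cert(X,g)$.
\end{itemize}
In (L2) the pointer only supplies the code $\code Z$. These rules and the operations $\mathsf{eq}$ are all the operations of $\mathbb M$.

\subsection{Total derivations}

\begin{lemma}\label{lem:read}
Consider a total derivation with at most $s$ nodes.
\begin{enumerate}[(i)]
\item Every set bit is that of a set of variables. Every code is $\code Z$ for a word $Z$ with $|\var(Z)|\le\log s$.
\item Fix the letters of the variables in $\var(Z)$. Then the pointer bits of a node with code $\code Z$ are constant, and each position of its view is $(\omega,v^\circ)$ for a fixed $\omega$ and a fixed variable $v$.
\item The data component of a node whose first set bit is $X$ depends only on the data letters of $X$.
\item Suppose a $\Gate$ node has code $\code Z$, where $Z$ has no repetitions, and set bit $X$. Then its view describes a circuit in $\mathscr C$ with at most $s$ gates and a labelling with variable set $X$. Its pointer names a gate, and its data component is the function of that gate.
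\end{enumerate}
\end{lemma}
\begin{proof}
By induction on (S1)--(S3), a derivation of $\Span(Y,W)$ contains a node $\Span(\emptyset,W\cup Y')$ for every $Y'\subseteq Y$. So a node $\Span(Y,\emptyset)$ forces $2^{|Y|}\le s$. Words are extended only by (P2) and (T2), which gives (i). Parts (ii) and (iii) are immediate inductions. For (iii), note that (G1) requires $v\in X$ and that (G2) uses certificates with the same $X$.

For (iv), Lemma~\ref{lem:code} shows that a pointer or table node with code $\code Z$ was built along exactly the word $Z$. By induction on $|Z|$ it is therefore the pointer to some $a\in[m]$, or the view of some table $T$ together with $\var(T)$. Here $m=2^{|Z|}\le s$.

The tuple $(x_1,\dots,x_d)$ ranges over all of $[m]^d$. Since $\Theta$ holds everywhere, $T$ describes a member of $\mathscr C$, and every variable of $T$ labels an input gate. In (G1) the side condition says that gate $a$ is an input labelled $v$. In (G2) all the views come from the same table, and the side conditions say that gate $a$ applies $\op$ to the gates $a_i$. The claim about the data follows by induction.
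\end{proof}

\begin{lemma}\label{lem:branch}
Suppose a total derivation with at most $s$ nodes contains $\Cert(X,g)$, where $|X|>\log s$. Then it contains a $\Gate$ node with set bit $X$, data $g$, and the code of a word without repetitions.
\end{lemma}
\begin{proof}
Suppose not. We show that there is a node $\Lp(Z,X,X,g)$ for every word $Z$ over $X$ without repetitions. For $Z=\varepsilon$ it is the premise of (L4).

Given such a node for $Z$, trace it back through (L3). We reach nodes obtained by (L1) or (L2), all with the same $\code Z$, $X$ and $g$. Rule (L1) is excluded by our assumption. So all come from (L2), and their singletons have union $X$. Hence there is a node $\Lp(Zv,X,X,g)$ for every $v\in X$.

Different words without repetitions have different codes. Thus there are at least $2^{|X|}>s$ nodes, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cert}]
Let $K(s)$ be the maximum of $K_0(s)$ and a sufficiently large multiple of $\log s$.

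(a) Let $C$ have $m=2^r$ gates. Form its table $T$, placing the label of gate $0$ in every entry whose variable is not prescribed by $u$. For each $Z\in X^r$, derive $\Tab(Z,T)$ and the pointers for $Z$ and its prefixes. With the necessary $\Span$ nodes, this takes $m^{O(1)}$ nodes for each $Z$. These nodes have their intended values even when $Z$ has repetitions, since the rules act on one assignment at a time.

Now treat the gates in order. For a gate $a$ computing $g$, derive $\Gate(Z,T,a,g)$ for every $Z\in X^r$. Every side condition states a true fact about $T$ and $C$. Apply (L1), then (L2) and (L3) to shorten the words one letter at a time, and finally (L4). As $|X|\le m$, the size is $m^{O(\log m)}$.

(c) This follows from Lemmas~\ref{lem:read} and~\ref{lem:branch}. The set bits, the words without repetitions, and their tables and pointers can be read off by polynomially many evaluations.

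(b) Consider the first node that is not total. The earlier nodes form a total derivation. Each side condition of the node involves only control components and input nodes, or only data components.

Suppose a condition of the first kind fails at $\alpha$. Keep the letters of the following variables, and set all other variables to $0$:
\begin{itemize}
\item the variables among the premises, and the variables in the words of the premises;
\item the variables selected at $\alpha$ by the positions of their views;
\item for each of their set bits that is $1$ at $\alpha$, one variable responsible for this.
\end{itemize}
By Lemma~\ref{lem:read}(i) and (ii) we have kept $O(\log s)$ variables and changed no control component of a premise. So the condition still fails.

Otherwise all conditions of the first kind hold everywhere. Then the premises that have data components have the same first set bit $X$. If $|X|\le K(s)$, take a failing assignment and set the variables outside $X$ to $0$. By Lemma~\ref{lem:read}(iii) it still fails.

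Suppose $|X|>K(s)$. By (c), the data of every earlier node $\Cert(X,g)$ is an $(X,s)$-function. Data is created only by (G1) and (G2), so the data of every earlier node with first set bit $X$ is a total $(X,s)$-term. The failing condition is therefore the equality of two total $(X,s)$-terms, or the definedness of an $(X,s)$-term in (G2). Tameness supplies the required assignment.
\end{proof}

\section{A tame class for every polynomial-time function}\label{sec:tame}

Fix $F$ as in the definition of $\Pi(F)$, and let $Q$ be the set of subsets of $D^k$. From a string $x$ and a length $j$ we can build, in polynomial time, a circuit $G_{x,j}$ over $Q$ whose last gate computes $F(x,w)$ for $w\in\Sigma^j$. Each of its gates is either a \emph{leaf}, which is a constant or $\kappa(w_i)$ for some $\kappa\colon\Sigma\to Q$, or applies a binary operation on $Q$ to earlier gates. This is the usual simulation by Boolean circuits, followed by collecting the $|D|^k$ output bits in one element of $Q$. Write $g_t(w)$ for the value of gate $t$.

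These circuits need not be tame, because comparing two of their gates may be hard. We shall make the comparison easy by attaching fingerprints.

Let $\Delta_0=\F_2^c$. The $c$ bits of a variable $v$ are split into a \emph{hash bit} $v^\sharp$, four \emph{selector bits}, and enough further bits to define a surjection $v\mapsto\sigma(v)\in\Sigma$. Throughout, $n=2^\ell$, where $\ell$ is larger than a constant depending on $F$, and $R=40\ell^2$.

\subsection{Fingerprints}

Let $\Lambda_\ell$ be the lexicographically ordered set of pairs $(p,a)$, where $p$ is one of the first $4\ell$ odd primes and $a\in[p]$. Its size is $\ell^{O(1)}$ and is strictly increasing in $\ell$. Put $N_\ell=8\ell|\Lambda_\ell|$, so that $N_\ell\ge 20\ell$.

\begin{lemma}\label{lem:random}
In time $2^{\ell^{O(1)}}$ one can compute:
\begin{enumerate}[(i)]
\item a map $\chi\colon\{0,\dots,n\}^2\to\Lambda_\ell$ that is surjective on $P\times P$ for every $P\subseteq\{1,\dots,n\}$ of size $N_\ell$;
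\item $n^4$ functions $f_\beta\colon\F_2^R\to\{1,-1\}$ such that
\[\bigl|\Ex_{(y,y')\in U}\,f_\beta(y)f_{\beta'}(y')\bigr|\le n^{-5}\]
whenever $\beta\ne\beta'$ and $U$ is a subspace of $\F_2^R\times\F_2^R$ whose first projection has dimension at least $20\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both properties can be checked by brute force in the stated time. Random polynomials of degree $\ell^{O(1)}$ over a field of order $2^{\ell^{O(1)}}$ give $\ell^{O(1)}$-wise independent values, from a sample space that we can search. It suffices to show that such a choice succeeds with positive probability.

For (i), take $N_\ell^2$-wise independent values, in which every label has probability at least $1/(2|\Lambda_\ell|)$. A given label is missed on a given $P\times P$ with probability at most $\exp(-4\ell N_\ell)$. There are at most $|\Lambda_\ell|2^{\ell N_\ell}$ such events.

For (ii), put $\mu=2\ell^5$ and take $2\mu$-wise independent uniform signs. Fix $\beta,\beta',U$, and call the average $Y$. The moment $\Ex Y^\mu$ is the same as for fully independent signs. In that case, given $f_{\beta'}$, we have $Y=\sum_y c_yf_\beta(y)$ with $\sum_y c_y^2\le2^{-20\ell}$. Khintchine's inequality gives $\Ex Y^\mu\le(\mu2^{-20\ell})^{\mu/2}$. Hence $|Y|>2^{-5\ell}$ has probability at most $(\mu2^{-10\ell})^{\mu/2}\le2^{-\mu}$. There are at most $n^82^{4R^2}<2^\mu$ triples $(\beta,\beta',U)$.
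\end{proof}

From now on, $\chi$ and the $f_\beta$ are the objects that this algorithm returns for $\ell$. Identify the field $\F_{n^2}$ with $\F_2^{2\ell}$. For a word $u$ of $n$ variables and $\xi\in\F_{n^2}$, put
\[h_\xi(u)=\Bigl(\sum_{i=1}^n\xi^{ij}u_i^\sharp\Bigr)_{1\le j\le20\ell}\in\F_2^R.\]
This is an $\F_2$-linear function of the hash bits. The construction and the next argument are due to Gabizon and Raz \cite{GR}.

\begin{lemma}\label{lem:rank}
If $|\var(u)|\ge20\ell$, then $h_\xi(u)$ has rank at least $20\ell$ for some $\xi$.
\end{lemma}
\begin{proof}
Choose $20\ell$ variables of $u$, and for each such $v$ put $P_v(\xi)=\sum_{i:u_i=v}\xi^i$. These polynomials are monic and have distinct degrees. In the expansion of $\det(P_v(\xi^j))_{j,v}$, the rearrangement inequality shows that exactly one term has the largest degree. So the determinant is a non-zero polynomial of degree at most $(20\ell)^2n<n^2$. At a non-root, the columns of the chosen variables are independent over $\F_{n^2}$, and hence over $\F_2$.
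\end{proof}

Index the functions $f_\beta$ by pairs $(\xi,i)$ with $\xi\in\F_{n^2}$ and $i\in[n^2]$. For a string $\mathbf y\in\{0,1\}^{n^2}$ define an integer-valued function of the hash bits by
\[S(u,\mathbf y)=\sum_{\xi,i}\mathbf y_i\cdot\frac{1+f_{\xi,i}(h_\xi(u))}2 .\]
Its values lie between $0$ and $n^4$. Decorrelating the outputs for all seeds and then adding them is an idea we borrow from the extractors of \cite{CZ,Li}.

\begin{lemma}\label{lem:sep}
Let $u,u'$ be words of length $n$, each with at least $20\ell$ distinct variables. If $S(u,\mathbf y)=S(u',\mathbf y')$ as functions, then $\mathbf y=\mathbf y'$.
\end{lemma}
\begin{proof}
Otherwise we may assume that $\mathbf y_i=1$ and $\mathbf y'_i=0$. Take $\xi$ from Lemma~\ref{lem:rank} for $u$, put $\psi=f_{\xi,i}(h_\xi(u))$, and average over the hash bits.

For any linear map $h'$ into $\F_2^R$, the pair $(h_\xi(u),h')$ is uniform on a subspace. So $|\Ex[\psi f_\beta(h')]|\le n^{-5}$ for every $\beta\ne(\xi,i)$. Taking $h'=0$ gives $|\Ex\psi|\le n^{-5}$. Thus, in either sum, a summand with index other than $(\xi,i)$ has inner product at most $n^{-5}$ in absolute value with $\psi$. The summand with index $(\xi,i)$ contributes $(1+\Ex\psi)/2$ in the first sum and is zero in the second. Therefore
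\[\Ex[\psi S(u,\mathbf y)]\ge\tfrac12-\tfrac1n>\tfrac1n\ge\Ex[\psi S(u',\mathbf y')],\]
a contradiction.
\end{proof}

A gate can hold only boundedly many bits, so we compress $S$ with the help of the selector bits. For $b=1,\dots,4$ let $i_b$ be the first position of $u$ whose $b$th selector bit is $1$, or $0$ if there is none. Put
\[\lambda_u=\chi(i_1,i_2),\qquad\lambda'_u=\chi(i_3,i_4).\]
The \emph{order bit} $o_u$ is $1$ when $\lambda_u\le\lambda'_u$. For an integer-valued function $S$, the \emph{residue bit} $\res_u(S)$ is $1$ when $S\equiv a\pmod p$, where $(p,a)=\lambda_u$.

Call $(n,x,j)$ \emph{admissible} if $|x|$, $j$ and the size of $G_{x,j}$ are at most $n$. For each $n$, use fields of fixed width to encode the triples $(x,t,w)$ injectively by strings $\mathbf y(x,t,w)\in\{0,1\}^{n^2}$. For fixed $x$, $t$ and $|w|$, each bit then depends on at most one letter of $w$. Given an admissible $(n,x,j)$, a word $u$ of length $n$ and a gate $t$ of $G_{x,j}$, put
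\[w=\sigma(u_1)\dots\sigma(u_j),\qquad\varphi_t=\res_u\bigl(S(u,\mathbf y(x,t,w))\bigr),\qquad\Val_t=(o_u,\varphi_t,g_t(w)).\]
We call $\varphi_t$ the \emph{fingerprint} and $\Val_t$ a \emph{value function}.

\begin{lemma}\label{lem:finger}
Let $u,u'$ have lengths $2^\ell,2^{\ell'}$ and the same variable set $X$, with $|X|\ge N_\ell,N_{\ell'}$.
\begin{enumerate}[(i)]
\item If $o_u=o_{u'}$, then $\ell=\ell'$ and $\lambda_u=\lambda_{u'}$.
\item Two value functions, for $u$ and $u'$, that agree in their first two components are equal.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P$ be the set of positions at which a variable first occurs in $u$. The pair $(i_1,i_2)$ takes every value in $P\times P$, so $\lambda_u$ is onto $\Lambda_\ell$. Likewise $\lambda_{u'}$ is onto $\Lambda_{\ell'}$. Now $\lambda'_u$ is the same function as $\lambda_u$, applied to the other two selector bits. So $o_u$ describes the total preorder that $\lambda_u$ induces on the settings of the first two selector bits. This preorder determines $|\Lambda_\ell|$, hence $\ell$, and then the surjection $\lambda_u$. This proves (i).

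For (ii), fix all bits except the selector bits. Varying these produces every pair $(p,a)$, so the two sums are congruent modulo each of the $4\ell$ primes. The product of the primes exceeds $n^4$, so the sums are equal. Now fix only the bits that define $\sigma$. By Lemma~\ref{lem:sep} the two triples $(x,t,w)$ coincide, and they determine $g_t(w)$.
\end{proof}

\subsection{The circuits}

Besides its input sort $\Delta_0$, the algebra $\mathbb E$ has the sorts
\[\mathsf{bit}=\{0,1\},\qquad\mathsf{ctr}=\{0,1\}^2,\qquad\mathsf{ins}=\{0,1\}^4\times Q^{Q\times Q},\]
and three copies $\mathsf{leaf}$, $\mathsf{val}$, $\mathsf{out}$ of $\{0,1\}^2\times Q$. Its operations are:
\begin{itemize}
\item the coordinate maps $\Delta_0\to\mathsf{bit}$, and the constants and binary operations on $\mathsf{bit}$;
\item $\mathsf{pair}\colon\mathsf{bit}\times\mathsf{bit}\to\mathsf{ctr}$, which pairs its arguments;
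\item $\mathsf{ite}(b,(o,c_1),(o,c_0))=(o,c_b)$, from $\mathsf{bit}\times\mathsf{ctr}^2$ to $\mathsf{ctr}$;
\item $\mathsf{load}_\kappa((o,c_0),v)=(o,c_0,\kappa(\sigma(v)))$, from $\mathsf{ctr}\times\Delta_0$ to $\mathsf{leaf}$, for each $\kappa\colon\Sigma\to Q$;
\item $\mathsf{join}_\gamma((o,c_0),(o,c_1),(o,c_2))=(o,c_0,c_1,c_2,\gamma)$, from $\mathsf{ctr}^3$ to $\mathsf{ins}$, for each binary operation $\gamma$ on $Q$;
\item $\mathsf{exec}((o,c_0,c_1,c_2,\gamma),(o,c_1,q_1),(o,c_2,q_2))=(o,c_0,\gamma(q_1,q_2))$, from $\mathsf{ins}\times\mathsf{val}^2$ to $\mathsf{val}$;
\item the identity maps $\mathsf{start}\colon\mathsf{leaf}\to\mathsf{val}$ and $\mathsf{finish}\colon\mathsf{val}\to\mathsf{out}$.
\end{itemize}
An operation is undefined unless the repeated letters in its description match.

Call a function of the assignment \emph{simple} if it is determined by at most $R+c$ linear forms in the bits, or by the positions $i_1,\dots,i_4$ of $u$. For admissible $(n,x,j)$, the circuit $C(n,x,j)$ has $n$ input gates, whose labelling we call $u$, followed by four parts.
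\begin{enumerate}
\item Gates of sort $\mathsf{bit}$ compute $o_u$ and $\res_u(z)$ for the integers $0\le z\le n^4$. For each gate $t$ of $G_{x,j}$ they also compute the $n^4$ summands $\delta_1,\delta_2,\dots$ of $S(u,\mathbf y(x,t,w))$. We form the linear forms one bit at a time, form the disjunctions of the selector bits over prefixes of $u$, and then use disjunctive normal forms. In this way \emph{every} gate of sort $\mathsf{bit}$ is simple.
\item For each $t$, gates of sort $\mathsf{ctr}$ compute
\[H_{i,z}=\bigl(o_u,\res_u(\delta_1+\dots+\delta_i+z)\bigr)\qquad(0\le i\le n^4,\ 0\le z\le n^4-i).\]
Here $H_{0,z}$ comes from $\mathsf{pair}$, and $H_{i,z}=\mathsf{ite}(\delta_i,H_{i-1,z+1},H_{i-1,z})$. The last of them is $(o_u,\varphi_t)$.
\item For a leaf $t$, the operations $\mathsf{load}_\kappa$ and $\mathsf{start}$ compute $\Val_t$. If $t$ applies $\gamma$ to $t_1,t_2$, then $\mathsf{join}_\gamma$ computes $(o_u,\varphi_t,\varphi_{t_1},\varphi_{t_2},\gamma)$, and $\mathsf{exec}$ computes $\Val_t$. We apply $\mathsf{finish}$ to the last gate only. So there is one gate of sort $\mathsf{out}$, and its third component is $F(x,w)$.
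\item Constant gates of sort $\mathsf{bit}$ pad the circuit to $2^{\ell^{c'}}$ gates, and the last of them spell out $x$ and $j$. The integer constant $c'$ is so large that the previous parts take much less time than this to construct.
\end{enumerate}
Let $\mathscr C_F$ be the class of these circuits. They are total. The class is in P, since we can read $(n,x,j)$ from a circuit and rebuild it.

\subsection{Tameness}

We use a standard fact about sparse polynomials (compare \cite{RB}). A \emph{character} is a function $(-1)^{l}$, where $l$ is a linear form over $\F_2$.

\begin{lemma}\label{lem:sparse}
Let $p$ be an odd prime, and let $\Psi$ be an $\F_p$-linear combination of at most $M$ characters. If $\Psi(\alpha)\ne0$, then $\Psi(\alpha')\ne0$ for some $\alpha'\le\alpha$ (bitwise) with at most $\log M$ ones.
\end{lemma}
\begin{proof}
Take a minimal $\alpha'\le\alpha$ with $\Psi(\alpha')\ne0$. On the subcube below $\alpha'$, the function $\Psi$ is non-zero at exactly one point. Its unique expansion there involves every character of the subcube, and there can be at most $M$ of these.
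\end{proof}

\begin{lemma}\label{lem:light}
Take a bounded number of simple functions and residue bits that occur in labelled members of $\mathscr C_F$ with at most $s$ gates. Suppose that all the residue bits have the same function $\lambda_u$. Then every joint value of these functions is attained at an assignment of weight $(\log s)^{O(1)}$.
\end{lemma}
\begin{proof}
Fix $\alpha$. Let $p$ be the prime in $\lambda_u(\alpha)$, or $3$ if there are no residue bits. List the linear forms that determine the simple functions of the first kind. For each word involved and each selector bit, add to the list the bit that is the first $1$ at $\alpha$, if there is one. Let $\Psi$ be $1$ where all listed forms, and all the sums $S$ in the residue bits taken modulo $p$, have the same values as at $\alpha$. Let it be $0$ elsewhere.

A function of $\rho$ linear forms is a combination of $2^\rho$ characters over $\F_p$. So each sum $S$ is a combination of at most $n^42^{R+c}+1$ characters. The indicator of $S\equiv a$ is $1-(S-a)^{p-1}$. Since $n\le s$ and $p=(\log s)^{O(1)}$, the function $\Psi$ involves $2^{(\log s)^{O(1)}}$ characters.

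Take $\alpha'\le\alpha$ from Lemma~\ref{lem:sparse}. It keeps each first $1$ and creates no earlier one, so the positions $i_b$ are unchanged. Hence all the given functions have the same values at $\alpha'$ as at $\alpha$.
\end{proof}

\begin{proposition}\label{prop:tame}
The class $\mathscr C_F$ is tame.
\end{proposition}
\begin{proof}
Let $K_0(s)$ exceed the bound in Lemma~\ref{lem:light} and all $N_\ell$ with $\ell\le\log s$, and let $|X|>K_0(s)$. The $(X,s)$-functions of the input sort and of sort $\mathsf{bit}$ are simple. Every other $(X,s)$-function has an order bit $o_u$ as first component, and its remaining bits are residue bits for the same $u$. The last component is simple in sort $\mathsf{leaf}$ and constant in sort $\mathsf{ins}$.

A term is defined when the order bits of its arguments agree and, for $\mathsf{exec}$, when two pairs of residue bits agree. If the order bits differ somewhere, apply Lemma~\ref{lem:light} to them. If not, all the residue bits have the same $\lambda_u$ by Lemma~\ref{lem:finger}(i), and Lemma~\ref{lem:light} applies to these. This proves condition (i) of Definition~\ref{def:tame}.

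Now take two total terms of the same sort. For the input sort and $\mathsf{bit}$, Lemma~\ref{lem:light} applies directly. Otherwise their first components are simple, and we are done if these differ. If they are equal, then all residue bits in the arguments of both terms have the same $\lambda_u$. Lemma~\ref{lem:light} then covers a difference in any component, except the third component in the sorts $\mathsf{val}$ and $\mathsf{out}$.

It remains to show that terms of these two sorts cannot differ in the third component alone. By Lemma~\ref{lem:finger}(ii), it suffices to show that each total term of these sorts is a value function. This is clear for $\mathsf{start}$ and $\mathsf{finish}$. In a total $\mathsf{exec}$ term, the first argument is $(o_u,\varphi_t,\varphi_{t_1},\varphi_{t_2},\gamma)$ for a gate $t$ that applies $\gamma$ to $t_1,t_2$. The other arguments are value functions that agree with $\Val_{t_1}$ and $\Val_{t_2}$ in their first two components. By Lemma~\ref{lem:finger}(ii) they equal $\Val_{t_1}$ and $\Val_{t_2}$, so the term is $\Val_t$.
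\end{proof}

\section{From algebra to the QCSP}\label{sec:structure}

\begin{theorem}\label{thm:realise}
For every $F$ there is a finite structure $\mathcal B$ such that $\Pi(F)$ reduces to $\QCSP(\mathcal B)$ in quasipolynomial time, and $\QCSP(\mathcal B)$ is decidable in quasipolynomial time with oracles for $\Pi(F)$ and $\SAT$. If $k=0$, the oracle for $\SAT$ is not needed.
\end{theorem}

Let $\mathbb M$ be the algebra that Theorem~\ref{thm:cert} gives for $\mathscr C_F$. The domain of $\mathcal B$ is the disjoint union of the sorts of $\mathbb M$, a further sort $D^+=D\times\{0,1\}$, and an element $\bot$. A position of a relation is \emph{restricted} to a sort if it may hold only $\bot$ or an element of that sort. There are two kinds of relation.
\begin{itemize}
\item For each operation $\op$ of $\mathbb M$ there is a relation $R_\op(s_1,\dots,s_h,s_0)$. The last position is restricted to the result sort. Each argument position is restricted to its sort, except that positions of the input sort are unrestricted. Subject to this, the relation holds if some argument lies outside its sort, or if $\op(s_1,\dots,s_h)$ is defined and equals $s_0$.
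\item There is a relation $\mathrm{Out}(s_0,y_1,\dots,y_k)$. The first position is restricted to $\Cert_{\mathsf{out}}$ and the others to $D^+$. Subject to this, it holds if $s_0=\bot$, or if $s_0=(b,(o,c_0,q))$ and $y_i=(d_i,b)$ for some $(d_1,\dots,d_k)\in q$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:realise}]
\emph{From $\Pi(F)$ to $\QCSP(\mathcal B)$.} Let $X$ be the set of universal variables of the instance, which we may assume non-empty. For each constraint $(x,u;y_1,\dots,y_k)$ choose $n\ge|u|+|X|$, of polynomial size, with $(n,x,|u|)$ admissible. Extend $u$ to a word of length $n$ with variable set $X$. Apply Theorem~\ref{thm:cert}(a) to the $\mathsf{out}$ gate of $C(n,x,|u|)$.

Introduce a variable for each non-input node, with the atom $R_\op$ that defines it. Add the atom $\mathrm{Out}(s_0,y_1,\dots,y_k)$, where $s_0$ is the resulting $\Cert$ node. Quantify $X$ universally, and then everything else existentially.

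When $X$ takes values in $\Delta$, the nodes are forced to their computed values. The $\mathrm{Out}$ atoms then express exactly the given constraints, with a common extra bit $b$. A value outside $\Delta$ can be answered as if it were $0$, since it makes every atom in which it occurs true. So the sentence is true if and only if the instance is.

\medskip
\emph{From $\QCSP(\mathcal B)$ to $\Pi(F)$.} Take any pH-sentence. First remove the equalities. If they identify a universal variable with an earlier variable, the sentence is false. Otherwise replace each class of variables by its earliest member.

We next assign sorts to some of the variables. Universal variables get the input sort. An $R_\op$ atom becomes \emph{active} once all its arguments have the right sorts, and its last variable then gets the result sort. An $\mathrm{Out}$ atom is active if its first variable has sort $\Cert_{\mathsf{out}}$, and its other variables then get sort $D^+$. Repeat until nothing changes.

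The active $R_\op$ atoms, in order of activation, form a derivation. The first atom to give a variable its sort defines the node of that variable. Consider the following conditions.
\begin{enumerate}[(1)]
\item No variable with a sort occurs in a position restricted to another sort.
\item The derivation is total, and any two of its nodes that belong to the same variable compute the same function.
\item The node of an existential variable does not depend on any universal variable quantified later.
\end{enumerate}
Under these conditions, each active $\mathrm{Out}$ atom has a node $\Cert(X,g)$. We call $X$ the \emph{set} of the atom. The third component of $g$ gives a relation on $D$ for each assignment to $X$.
\begin{enumerate}[(1)]
\setcounter{enumi}{3}
\item All active $\mathrm{Out}$ atoms that contain a given variable of sort $D^+$ have the same set $X$, and that variable is quantified after all of $X$.
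\item For each $X$ and each assignment of $X$ into $\Delta$, the relations given by the active atoms with set $X$ can be satisfied together in $D$.
\end{enumerate}

We claim that the sentence is true if and only if (1)--(5) hold. Suppose it is true, and follow a winning strategy against plays in $\Delta$. Each variable with a sort is forced into that sort, and each node to its computed value. This gives (1), (2) and (3). The second coordinate of a variable of sort $D^+$ is forced to be the set bit $X$, which depends on every member of $X$. This gives (4), and the first coordinates give (5).

Conversely, assume (1)--(5). The existential player reads any universal move outside $\Delta$ as $0$. She gives each variable that has a node its computed value, which is possible by (3). For each $X$ and each assignment to $X$ she fixes a solution as in (5), and plays it with the bit $X$ attached. This is possible by (4). She gives $\bot$ to all variables without a sort. All restrictions hold by (1). Every active atom holds. Every inactive atom has an argument outside the required sort, so it holds too.

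It remains to decide the conditions. Condition (1) is syntactic. For (2), add $\mathsf{eq}$ nodes. For (3), take each universal variable $v$ in turn and copy the derivation with $v$ replaced by a new variable. Then join the node of each existential variable quantified before $v$ to its copy by $\mathsf{eq}$. Conditions (2) and (3) now say that one derivation, of polynomial size $s$, is total. By Theorem~\ref{thm:cert}(b) it suffices to evaluate it at the quasipolynomially many assignments of weight at most $K(s)$. After this, (4) is easy to check.

Consider (5) for a set $X$. If $|X|\le K(s)$, try all assignments to $X$, using the oracle for $\SAT$ when $k>0$. If $|X|>K(s)$, apply Theorem~\ref{thm:cert}(c). For each atom it finds a circuit $C(n,x,j)$ and a labelling $u$ such that $g$ is computed by the unique $\mathsf{out}$ gate. The relation of the atom is then $F(x,\sigma(u_1)\dots\sigma(u_j))$. As $\sigma$ is onto, condition (5) for $X$ is an instance of $\Pi(F)$.
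\end{proof}

\section{Back to complexity}\label{sec:back}

We first show that the problems $\Pi(F)$ fall under the two cases of Theorem~\ref{thm:realise}. Turning boundedly many universal variables into a CSP over a power is a known device; see \cite{ZhukPGP}.

\begin{lemma}\label{lem:dich}
Each problem $\Pi(F)$ is NP-hard or polynomial-time many-one equivalent to some $\Taut(L)$.
\end{lemma}
\begin{proof}
Call an instance \emph{small} if its universal variables are among $z_a$, for $a\in\Sigma$. Let $\mathcal Z$ be the finite set of assignments to these variables. A constraint $(x,u;\bar y)$ of a small instance defines a $k$-ary relation on $D^{\mathcal Z}$, which requires the coordinates at each $\alpha\in\mathcal Z$ to lie in $F(x,\alpha(u))$. This relation can be computed in polynomial time. Only finitely many relations arise, and we fix one pair $(x,u)$ for each. Thus the small instances are polynomial-time equivalent to the CSP of a finite structure. By the CSP dichotomy they are NP-hard or in P. (For $k=0$ they are plainly in P.)

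Suppose they are in P. For an instance $I$ with universal variables $v_1,\dots,v_j$ and a word $u$ of $j$ variables, let $I[u]$ be obtained by substituting $u_i$ for $v_i$. Put $(I,w)$ in $L$ if $I[z_{w_1}\dots z_{w_j}]$ is true, and put all ill-formed pairs in $L$. Then $L$ is in P.

A well-formed instance $(I,u)$ of $\Taut(L)$ is true if and only if $I[u]$ is. In one direction, identifying universal variables preserves truth. In the other, any assignment $\alpha$ is recovered from $w=\alpha(u)$ by setting $z_a=a$.
\end{proof}

\begin{lemma}\label{lem:pi2}
For every $\mathcal A$, the restriction of $\QCSP(\mathcal A)$ to $\forall^*\exists^*$-sentences is polynomial-time many-one equivalent to some $\Pi(F_{\mathcal A})$.
\end{lemma}
\begin{proof}
Take $\Sigma=D=A$, and let $k\ge2$ bound the arities. If $x$ names a relation of $\mathcal A$ or equality, let $F_{\mathcal A}(x,\varepsilon)$ be that relation, padded with free coordinates. For one further name $\#$ and $a\in A$, let $F_{\mathcal A}(\#,a)=\{a\}\times A^{k-1}$. All other values are $A^k$. The non-trivial constraints are then the atoms on existential variables and the equalities between an existential and a universal variable. Every $\forall^*\exists^*$-sentence is easily put in this form.
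\end{proof}

Let $\phi=\exists y_0\forall x_1\exists y_1\dots\forall x_n\exists y_n\,\Psi$. Every pH-sentence has this form after adding dummy variables. Let $\mathcal T$ be a rooted tree with all leaves at depth $n$. Give each vertex at depth $i$ its own copy of $y_i$ and, if $i>0$, of $x_i$. Let $\phi_{\mathcal T}$ be the $\forall^*\exists^*$-sentence that asserts $\Psi$ along every branch.

\begin{lemma}\label{lem:tree}
Suppose $\QCSP(\mathcal A)$ is not Pspace-hard. If $\phi$ is true, then every $\phi_{\mathcal T}$ is true. If $\phi$ is false, then $\phi_{\mathcal T}$ is false for some $\mathcal T$ of polynomial size. It is also false for a tree $\mathcal T$ that can be computed from $n$ in quasipolynomial time.
\end{lemma}
\begin{proof}
A winning strategy for $\phi$ can be played along all branches at once. Suppose $\phi$ is false, and take $S$ and $N=N(n)$ from Theorem~\ref{thm:zhuk}. Let $\mathcal T$ contain the tree of prefixes of $S$ as a rooted subtree. Give the universal variables on this subtree the values prescribed by $S$. A successful reply in $\phi_{\mathcal T}$ would be a winning strategy against $S$, so $\phi_{\mathcal T}$ is false. The prefix tree itself has polynomial size.

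For the last claim we use a universal tree, as in algorithms for parity games \cite{Universal}. Let $\mathcal T$ consist of the sequences of at most $n$ positive integers with product at most $N$. Each has at most $\log N$ entries other than $1$, so $\mathcal T$ has quasipolynomial size. To embed a tree with at most $N$ leaves, number the children of each vertex in decreasing order of their numbers of leaves. The $i$th child has at most a fraction $1/i$ of the leaves of its parent. Hence the product of the numbers along any branch is at most $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Pspace-complete QCSPs exist, for example quantified $3$-satisfiability. Every QCSP is in Pspace, and one that is not Pspace-hard is $\equiv_\qp\Pi(F_{\mathcal A})$ by Lemmas~\ref{lem:pi2} and~\ref{lem:tree}.

Conversely, take any $F$. If $\Pi(F)$ is NP-hard, Theorem~\ref{thm:realise} gives $\QCSP(\mathcal B)\equiv_\qp\Pi(F)$. Otherwise Lemma~\ref{lem:dich} replaces $\Pi(F)$ by some $\Taut(L)$, and we apply Theorem~\ref{thm:realise} with $k=0$.
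\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:low} and~\ref{thm:gap}]
Each $\Taut(L)$ is in co-NP, and is equivalent to a QCSP by the case $k=0$ of Theorem~\ref{thm:realise}. An NP-hard QCSP that reduces to $\SAT$ is equivalent to the ordinary tautology problem, which has the form $\Taut(L)$.

Suppose $\QCSP(\mathcal A)$ is not NP-hard. Then it is not Pspace-hard, and $\Pi(F_{\mathcal A})$ is not NP-hard. By Lemmas~\ref{lem:dich} and~\ref{lem:pi2}, the $\forall^*\exists^*$-sentences form a problem many-one equivalent to some $\Taut(L)$, and so lie in co-NP. Lemma~\ref{lem:tree} gives $\QCSP(\mathcal A)\equiv_\qp\Taut(L)$. It also gives a polynomial certificate for a false $\phi$: a tree $\mathcal T$ of polynomial size, with a certificate that $\phi_{\mathcal T}$ is false.
\end{proof}

Questions about the degrees of QCSPs can now be answered without building any structure. We give two examples.

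\begin{corollary}\label{cor:dense}
If $\QCSP(\mathcal A_1)<_\qp\QCSP(\mathcal A_2)\le_\qp\SAT$, then some QCSP lies strictly between the two. Unless NP is in quasipolynomial time, there are therefore infinitely many inequivalent QCSPs that are not in P, not NP-hard and not co-NP-hard.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:low}, replace the two problems by $\Taut(L_1)$ and $\Taut(L_2)$. Name variables by order of first occurrence, and let the size of $(x,u)$ be $|x|+|u|$. Ladner's delayed diagonalisation \cite{Ladner} applies unchanged to $\le_\qp$, since it needs only an effective list of clocked oracle machines. It gives a set $H$ of sizes, decidable in polynomial time in unary, such that the join of $\Taut(L_1)$ with the restriction of $\Taut(L_2)$ to $H$ lies strictly between the two.

This restriction is $\Taut(L_2')$, where $L_2'$ adds to $L_2$ all pairs whose size is outside $H$. The join is again of the form $\Taut(L)$: use the product alphabet, and let the first bit of $x$ choose the test. Now apply Theorem~\ref{thm:low}. For the last claim, start from a trivial QCSP and an NP-complete one.
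\end{proof}

\begin{corollary}\label{cor:affine}
For each string $x$, let $W_x$ be empty or an affine subspace of $\F_2^{p(|x|)}$, where $p$ is a polynomial. Suppose that $w\in W_x$ is decidable in polynomial time. Then the problem of finding an affine basis of $W_x$, or reporting that it is empty, is $\equiv_\qp$ to a QCSP.
\end{corollary}
\begin{proof}
Let $L$ consist of the pairs $((x,\pi),w)$ such that $w\notin W_x$ or $\pi$ is not a prefix of $w$. Identifications and prefixes are linear conditions, so a basis of $W_x$ decides $\Taut(L)$. Conversely, prefix search with $\Taut(L)$ finds a point $w\in W_x$, if there is one. For each $i$ it also finds a point of $W_x$ that first differs from $w$ at position $i$, if there is one. These points form an affine basis. Apply Theorem~\ref{thm:low}.
\end{proof}

\section{Conclusion}

Collapsibility was introduced to explain why a QCSP is easy. In a polylogarithmic form it also serves to make a QCSP exactly as hard as one wishes, by making every unintended use of the template easy. At the quasipolynomial scale, classifying the QCSPs that are not Pspace-complete is the same task as classifying all the problems $\Pi(F)$.

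Our reductions are superpolynomial in several places. The hardest loss to avoid seems to be the loop over all address words in \S\ref{sec:cert}.

\begin{question}
Do Theorems~\ref{thm:main} and~\ref{thm:low} hold for polynomial-time Turing equivalence?
\end{question}

The upper bounds of \S\ref{sec:back} allow constants, but the structures of \S\ref{sec:structure} do not have them. A constant could fix a set bit at $1$ and so defeat the loop rules.

\begin{question}
Is every QCSP equivalent to the QCSP of a structure with all constants?
\end{question}

Finally, the description of the NP-hard degrees might be simplified. Each $\Pi(F)$ is equivalent to a problem $\Taut(L)$ in which $L$ is allowed to be in NP.

\begin{question}
Is $\Taut(L)$ equivalent to a QCSP for every $L$ in NP for which it is NP-hard?
\end{question}

\end{document}
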